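\documentclass[reqno,12pt]{article}
\usepackage[T2A,T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{defi}{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fgo}{\mathfrak f}
\newcommand{\ago}{\mathfrak a}
\newcommand{\MM}{\mathcal M}
\newcommand{\FF}{\mathcal F}
\newcommand{\antie}{{\fontencoding{T2A}\selectfont\CYREREV}}

\begin{document}

\title{Independence of values of $E$-, $G$- and \antie-functions\\ at almost all algebraic points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fischler and Rivoal conjectured that the theorems of Siegel--Shidlovskii and Beukers extend to the sums of divergent arithmetic Gevrey series (\antie-functions), and that the rings of values of $E$-, $G$- and \antie-functions meet pairwise in $\Qbar$. We prove unconditionally that, for given functions and relations of bounded degree, these predictions hold outside a very small set of points. Given polynomials in functions of the three kinds, at most $c(dh)^\kappa$ algebraic points of logarithmic height $\le h$ carry an unexpected linear relation over a number field of degree $\le d$. The height of the relation is arbitrary, and the shape of the bound is optimal. For instance, Gompertz's integral $\int_0^\infty e^{-t}(t+\alpha)^{-1}dt$ is irrational for all but $O((\log X)^{19})$ positive rational numbers $\alpha$ of height at most $X$. The method also shows that a transcendental entire solution of any linear differential equation over $\Qbar(z)$ takes rational values at only finitely many rational points.
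\end{abstract}

\section{Introduction}

We fix an embedding of $\Qbar$ into $\CC$. Let $(a_n)$ be a sequence of algebraic numbers such that the conjugates of $a_n$, and the common denominator of $a_0,\ldots,a_n$, are bounded by $C^{n+1}$. Assume that $\sum a_nz^n$ satisfies a linear differential equation over $\Qbar(z)$. Then the series
$$
\sum_{n\ge0}\frac{a_n}{n!}z^n,\qquad \sum_{n\ge0}a_nz^n,\qquad \sum_{n\ge0}n!\,a_nz^n
$$
are called an $E$-function, a $G$-function and an \antie-function respectively \cite{andre}.

An \antie-function $\fgo$ that is not a polynomial has radius of convergence zero. For each direction $\theta$ that is not anti-Stokes, Borel--Laplace summation turns $\fgo(1/z)$ into a function $\fgo_\theta(1/z)$. It is holomorphic in a sector of opening $>\pi$ bisected by $\theta$, where it has the asymptotic expansion $\fgo(1/z)$. Summation is an injective morphism of differential algebras. We always assume that $\theta$ is not anti-Stokes for the series involved.

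The values at algebraic points of these three kinds of functions form the rings $\mathbf E$, $\mathbf G$ and $\mathbf D$. The relations within $\mathbf E$ are described by the Siegel--Shidlovskii theorem \cite{shid} and its refinement by Beukers \cite{beukers}; see \cite{AF} for a recent account. Fischler and Rivoal \cite{FR} conjecture that
\begin{equation}\label{eq:conj}
\mathbf E\cap\mathbf D=\mathbf E\cap\mathbf G=\mathbf G\cap\mathbf D=\Qbar .
\end{equation}
Following a discussion of Andr\'e \cite{andre2}, they also state a division conjecture for \antie-functions, from which they deduce an analogue of Beukers' theorem \cite[Theorem 3]{FR}. It implies the transcendence of
$$
\delta(\alpha)=\int_0^\infty\frac{e^{-t}}{t+\alpha}\,dt
$$
for every algebraic $\alpha>0$. This integral is the sum of Euler's series, and $\delta(1)$ is Gompertz's constant.

The unconditional results on $\mathbf D$ come from $E$-functions. The typical one is that $\delta(1)$ and Euler's constant $\gamma$ are not both algebraic \cite{mahler,rivoal}. The classical results on $G$-functions require a point very close to the origin \cite{andrebook,bombieriG}. In December 2026, proofs were announced of Schanuel's conjecture, of the algebraic independence of the odd zeta values and of the Rohrlich--Lang conjecture, together with further results on periods. We know of them through \cite{feng,FB,joint} and do not use them. The irrationality of $\gamma$ is still listed as open in \cite{FB}.

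In this paper we fix the functions and let the point vary. We say that holomorphic functions $f_1,\ldots,f_n$ on a domain $\Omega$ are \emph{independent} if they satisfy, on no open subset, a non-trivial linear relation whose coefficients are algebraic over $\Qbar(z)$. A point $\xi\in\Omega$ is \emph{$d$-exceptional} for these functions if there is a number field $K$ of degree at most $d$, containing $\xi$, over which $f_1(\xi),\ldots,f_n(\xi)$ are linearly dependent. We write $\mathrm h(\xi)$ for the absolute logarithmic Weil height.

\begin{theo}\label{th1}
Let $\Omega\subset\CC$ be open and convex. Let $f_1,\ldots,f_n$ be polynomials, with complex coefficients, in $E$-functions, branches of $G$-functions and sums $\fgo_\theta(1/z)$ of \antie-functions, all holomorphic on $\Omega$. Assume that $f_1,\ldots,f_n$ are independent.

Then there exist $c,\kappa>0$ such that, for all $d,h\ge1$, the number of $d$-exceptional points $\xi\in\Omega$ with $\mathrm h(\xi)\le h$ is at most $c(dh)^\kappa$.
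\end{theo}

Nothing is assumed on the height of the relation. Counting theorems in the tradition of Bombieri and Pila \cite{BP,binyamini} bound the height of the values as well as that of the points, and so they do not prove that any value is irrational.

The bound is optimal up to the exponent. By Baker's theorem, $\log z$ and the logarithms of $r$ distinct primes are independent, and they have $\gg h^r$ exceptional rational points. The pair $(i\pi,\log z)$ has $\gg d^2$ exceptional roots of unity. The pair $(1,\sqrt z)$ shows that linear independence over $\Qbar(z)$ would not be a sufficient hypothesis.

\begin{coro}\label{cor1}
The numbers $\delta(\alpha)$ and $\int_\alpha^\infty e^{-t}dt/t$ are irrational for all but $O((\log X)^{19})$ rational numbers $\alpha=a/b$ with $1\le a,b\le X$.
\end{coro}

In particular $\delta(p)$ is irrational for almost all primes $p$. To our knowledge, it was not known that any such prime exists. The approach through $E$-functions needs multiplicative relations between the points, in order to eliminate $\log\alpha$ from formula \eqref{eq:delta} below.

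The next result is the conclusion of \cite[Theorem 3]{FR}, for relations of bounded degree and almost all points, without any conjecture.

\begin{theo}\label{th2}
Let $\fgo_1,\ldots,\fgo_n$ be \antie-functions, $\theta$ a direction and $t\ge1$. There exist $c,\kappa>0$ such that, for all $d,h\ge1$, all but at most $c(dh)^\kappa$ numbers $\xi\in\Qbar^*$ with $|\arg\xi-\theta|<\pi/2$ and $\mathrm h(\xi)\le h$ have the following property.

Let $K\ni\xi$ be a number field of degree at most $d$, and let $P\in K[X_1,\ldots,X_n]$ be a polynomial of degree at most $t$ such that
$P(\fgo_{1,\theta}(1/\xi),\ldots,\fgo_{n,\theta}(1/\xi))=0$.
Then there exists $Q\in\Qbar[Z,X_1,\ldots,X_n]$ such that
$$
Q(z,\fgo_1(z),\ldots,\fgo_n(z))=0\quad\text{and}\quad Q(1/\xi,X_1,\ldots,X_n)=P(X_1,\ldots,X_n).
$$
\end{theo}

The three conjectures \eqref{eq:conj} have the following common counterpart.

\begin{coro}\label{cor2}
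Let $F$ be an $E$-function and $\fgo$ an \antie-function, neither of them a polynomial. Let $G$ be a branch of a transcendental $G$-function on a convex open subset $\Omega$ of the half-plane $|\arg z-\theta|<\pi/2$. There exist $c,\kappa>0$ such that, for all but at most $c(dh)^\kappa$ algebraic numbers $\xi\in\Omega$ with $\mathrm h(\xi)\le h$, the numbers
$$
1,\quad F(\xi),\quad G(\xi),\quad \fgo_\theta(1/\xi)
$$
are linearly independent over every number field of degree at most $d$ containing $\xi$.
\end{coro}

Our proof uses no arithmetic property of the Taylor coefficients of $E$-functions. When there is no monodromy, the height of the point also disappears from the bound.

\begin{theo}\label{th3}
Let $F_1,\ldots,F_n$ be holomorphic on the complement of a finite subset of $\CC$ and linearly independent over $\Qbar(z)$. Assume that each satisfies a linear differential equation over $\Qbar(z)$. Then there exist $c,\kappa>0$ such that, for every $d\geq 1$, they have at most $c\,d^\kappa$ $d$-exceptional points.
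\end{theo}

For example, if $P\in\Qbar[z]$ is non-zero, every non-zero solution of $y''=P(z)y$ takes rational values at only finitely many rational points. The Schneider--Lang theorem \cite{lang} gives such a conclusion only for points where all derivatives also take values in a fixed number field.

These results do not settle the conjectures of \cite{FR}. They say nothing about a prescribed point, so the irrationality of $\delta(1)$ and of $\gamma$ remains open. Since the bounds depend on $d$, they exclude algebraic values of bounded degree and do not prove transcendence.

\medskip

The main obstacle is as follows. At a non-zero algebraic point, the solutions of the differential equation of an \antie-function have Taylor coefficients with factorial denominators. For an entire function of finite order, Schwarz's lemma on large discs makes up for this loss. But $\fgo_\theta(1/z)$ is ramified at $0$. We therefore write it as a sum of products $g(z)F(z)$, where $g$ carries the monodromy and $F$ is single-valued, and we work with $g(x)F(y)$ in \emph{two} variables. In $x$ the denominators grow only exponentially, and in $y$ large discs are available. The orders of vanishing used in the two variables differ by a logarithmic factor.

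We also treat the coefficients of the relation as variables transported by the dual system. This device is close to Chudnovsky's graded Pad\'e approximations \cite{chud,FRapprox}. The zero estimate combines the Wronskian arguments of Shidlovskii \cite{shid} and Dyson \cite{dyson,bombieriD}.

In \S\ref{sec2} we introduce the class of functions to which the method applies, state a lifting theorem for it, and deduce Theorems \ref{th1} and \ref{th3}. The lifting theorem is proved in \S\ref{sec3}. Theorem \ref{th2} and the corollaries are proved in \S\ref{sec4}.

\section{Admissible functions}\label{sec2}

\subsection{Definition and properties}

Let $A\in M_\mu(\Qbar(z))$ and let $q$ be a common denominator of its entries. Define $A_j$ by $Y^{(j)}=A_jY$ for the solutions of $Y'=AY$. We call $Y'=AY$ a \emph{$G$-system} if it satisfies Galochkin's condition: the coefficients of the polynomial matrices $q^jA_j/j!$, $j\le n$, have a common denominator at most $C^{n}$.

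We use the following known results.
\begin{itemize}
\item[(a)] Every $G$-function is a component of a solution of a $G$-system (the Chudnovskys' theorem). Direct sums, tensor products and duals of $G$-systems are $G$-systems. The system $Y'=z^{-1}\Lambda Y$ is a $G$-system if $\Lambda$ is a Jordan matrix with rational eigenvalues. See \cite[Chapters IV and VI]{andrebook}, \cite[\S3]{andre} and \cite{DGS}.
\item[(b)] If $\fgo$ is an \antie-function, then $\fgo(1/z)$ is annihilated by an $E$-operator. Such an operator has coefficients in $\Qbar[z]$ and no singularities except $0$ and $\infty$, and $0$ is at worst a regular singularity with rational exponents \cite[Theorems 4.3 and 6.1]{andre}.
\item[(c)] Let $\FF\subset\MM$ be fields of characteristic zero, with $\FF$ algebraically closed in $\MM$. Then $\MM\otimes_\FF\MM'$ is an integral domain for every field $\MM'\supset\FF$. Moreover $\MM$ is linearly disjoint over $\FF$ from every algebraic extension of $\FF$ \cite[Chapter VIII, \S4]{algebra}.
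\end{itemize}

\begin{defi}
A holomorphic function on a domain is \emph{admissible} if, near some point, it is a finite sum of products $gF$ of the following kind. The factor $g$ is a component of a solution of a $G$-system. The factor $F$ is holomorphic on the complement of a finite subset of $\CC$ and satisfies a linear differential equation over $\Qbar(z)$.
\end{defi}

The initial conditions of $g$ and $F$ are arbitrary complex numbers. By (a), the admissible functions on a domain form a $\CC$-algebra. It contains the $E$-functions and the branches of $G$-functions.

\begin{lem}\label{lem1}
Assume that a system $Y'=MY$ over $\Qbar(z)$ has the same monodromy, up to isomorphism, as a $G$-system. Then the components of its solutions are admissible. In particular $\fgo_\theta(1/z)$ is admissible for every \antie-function $\fgo$.
\end{lem}

\begin{proof}
Choose fundamental matrices $Y$ of the given system and $Y_0$ of the $G$-system $Y_0'=AY_0$ with the same monodromy matrices. Then $\Phi=YY_0^{-1}$ is single-valued and satisfies $\Phi'=M\Phi-\Phi A$. Hence the entries of $Y=\Phi Y_0$ are admissible.

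By (b), $\fgo_\theta(1/z)$ is a solution of an $E$-operator. The monodromy of this operator is that of $Y_0'=z^{-1}\Lambda Y_0$ for some $\Lambda$ as in (a).
\end{proof}

\subsection{A lifting theorem}\label{ssec22}

Let $Y'=AY$ be a $G$-system of size $\mu$, let $Y'=BY$ be any system of size $\nu$ over $\Qbar(z)$, and put $m=\mu\nu$. Fix a number field $k$ and a non-constant $q\in\Z[z]$ such that $qA$ and $qB$ have entries in $\mathcal O_k[z]$. Let $S$ be the set of zeros of $q$.

Let $g$ be a solution of $Y'=AY$ on a convex open set $\Omega\subset\CC\setminus S$. Let $F$ be a solution of $Y'=BY$ that is holomorphic on $\CC\setminus S$. Thus $g\otimes F$ is a column of $m$ functions.

A \emph{relation} at $\xi\in\Omega\cap\Qbar$ is a row $\lambda\in\Qbar^m$ such that $\lambda\cdot(g\otimes F)(\xi)=0$. It \emph{lifts} if there is a row $L(z)$ of functions, holomorphic at $\xi$ and algebraic over $\Qbar(z)$, such that
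$$
L(z)\cdot(g\otimes F)(z)=0\quad\text{and}\quad L(\xi)=\lambda .
$$
We call $\xi$ \emph{$d$-bad} if some relation $\lambda$ at $\xi$ does not lift and satisfies $[\Q(\xi,\lambda):\Q]\le d$.

\begin{theo}\label{th4}
There is a constant $c$, depending only on $A$, $B$, $k$ and $q$, such that the following hold for all $d,h\ge1$.

$(i)$ The number of $d$-bad points $\xi\in\Omega$ with $\mathrm h(\xi)\le h$ is at most $c(d^4h)^{3m+1}$.

$(ii)$ If $\mu=1$, $A=0$ and $g=1$, the number of $d$-bad points in $\CC\setminus S$ is at most $c\,d^{4m}$.
\end{theo}

\subsection{Proof of Theorems \ref{th1} and \ref{th3}}\label{ssec23}

We prove Theorem \ref{th1} for arbitrary independent admissible functions $f_1,\ldots,f_n$. This suffices by Lemma \ref{lem1}.

Taking direct sums, we find $A,B,g,F$ as above and constant rows $\gamma_i\in\Z^m$ such that $f_i=\gamma_i\cdot(g\otimes F)$ near some point. The set $\Omega\setminus S$ is connected and is a finite union of convex open sets. On each of them the same formulas hold for some branch of $g$. We may therefore assume that $\Omega\cap S=\emptyset$.

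Complete $f_1,\ldots,f_n$ by components of $g\otimes F$ to a maximal independent family, written as a column $f$. Then $g\otimes F=\Gamma f$ for a matrix $\Gamma$ of algebraic functions. By analytic continuation, this identity holds near every $\xi\in\Omega$ outside a finite set, with a branch of $\Gamma$ that is holomorphic at $\xi$. By independence, $\gamma_i\Gamma$ is the $i$-th unit row.

At such a point, suppose that $\sum\lambda_if_i(\xi)=0$ with $\lambda_i\in\Qbar$, and that the relation $\lambda=\sum\lambda_i\gamma_i$ lifts to $L$. Then $L\Gamma f=0$, so $L\Gamma=0$ by independence. Hence
$$
(\lambda_1,\ldots,\lambda_n,0,\ldots,0)=\lambda\Gamma(\xi)=0 .
$$
Thus every $d$-exceptional point outside a fixed finite set is $d$-bad. Theorem \ref{th1} follows from Theorem \ref{th4}$(i)$, with the bound $c(d^4h)^{3m+1}$.

A single-valued function that is algebraic over $\Qbar(z)$ belongs to $\Qbar(z)$. By (c), the functions of Theorem \ref{th3} are therefore independent. The same argument, with Theorem \ref{th4}$(ii)$, proves Theorem \ref{th3}.

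\section{Proof of Theorem \ref{th4}: separation of the variables}\label{sec3}

We prove $(i)$ in \S\S\ref{ssec31}--\ref{ssec36} and $(ii)$ in \S\ref{ssec37}. The letters $c,c_1,c_2,\ldots$ denote positive constants that depend only on $A,B,k,q$. The value of $c$ may change from one occurrence to the next. After replacing $d$ with $d[k:\Q]$, we may assume that the number fields of degree at most $d$ under consideration contain $k$.

\subsection{Reduction to a disc}\label{ssec31}

Put $\eta=dh$. Let $\xi\notin S$ have degree at most $d$ and height at most $h$. Its denominator and its conjugates are bounded by $e^\eta$. Liouville's inequality gives
$$
e^{-c_1\eta}\le\operatorname{dist}(\xi,S)\le e^{c_1\eta}.
$$
The region defined by these inequalities is covered by at most $c_2\eta$ discs $|z-z_0|\le r$, with $z_0$ in the region and $r=\operatorname{dist}(z_0,S)/20$. Indeed, a bounded number of discs suffices for each dyadic range of the distance.

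Fix one of these discs that meets $\Omega$. We have
\begin{equation}\label{eq:disc}
r\ge e^{-c_3\eta},\qquad |z_0|+9r\le e^{c_3\eta}.
\end{equation}
Since $\Omega$ is convex, $g$ extends holomorphically to $|z-z_0|<20r$. Let $\Delta$ be the disc $|z-z_0|<3r$.

Let $\xi_1,\ldots,\xi_J$ be distinct $d$-bad points with $|\xi_i-z_0|\le r$ and $\mathrm h(\xi_i)\le h$. For each $i$, let $\lambda_i$ be a relation at $\xi_i$ that does not lift, and let $K_i\supset k$ be a field of degree at most $d$ containing $\xi_i$ and the entries of $\lambda_i$. We set
\begin{equation}\label{eq:param}
\eps=\frac1{c_4d},\qquad D=\Big\lceil\frac{c_5\eta}{\eps^3}\Big\rceil,\qquad N_0=D\lceil2m\log_2D\rceil,\qquad J_0=15(N_0+1)^{2m-1},
\end{equation}
where $c_4$ and $c_5$ are large enough. In particular $\eta\le N_0$ and $N_0+1\le D^2$. We shall prove that
\begin{equation}\label{eq:goal}
J\le J_0(N_0+1)^m .
\end{equation}
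Summing over the discs then gives at most $c\eta(D\log D)^{3m-1}\le cD^{3m+1}$ points. This proves $(i)$, because $D\le c\,d^4h$.

From now on we assume that \eqref{eq:goal} is false.

\subsection{Transport of the relations}\label{ssec32}

On $\Delta^2$ we put
$$
\Theta(x,y)=g(x)\otimes F(y),\qquad \mathbf A=A(x)\otimes I_\nu,\qquad \mathbf B=I_\mu\otimes B(y),
$$
so that $\partial_x\Theta=\mathbf A\Theta$ and $\partial_y\Theta=\mathbf B\Theta$. A row $v$ is \emph{horizontal} if $\partial_xv=-v\mathbf A$ and $\partial_yv=-v\mathbf B$. There is a holomorphic invertible matrix $V$ on $\Delta^2$ whose rows form a basis of the horizontal rows.

Let $v_i$ be the horizontal row such that $v_i(\xi_i,\xi_i)=\lambda_i$. The function $v_i\Theta$ is constant and vanishes at $(\xi_i,\xi_i)$, so it is zero.

Let $\MM$ be the fraction field of the ring of holomorphic functions on $\Delta^2$. Let $X=(X_1,\ldots,X_m)$ be a row of indeterminates and put
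$$
\ell=\Theta_1X_1+\cdots+\Theta_mX_m\in\MM[X].
$$
Then $\ell(v_i)=0$. The next lemma is the only place where we use that $\lambda_i$ does not lift.

\begin{lem}\label{lem2}
Let $\ago$ be an ideal of $k(x,y)[X]$ whose elements vanish at $X=v_i$. If $Q\in\MM[X]$ and $\ell^jQ\in\ago\MM[X]$ for some $j\ge0$, then $Q(v_i)=0$.
\end{lem}

\begin{proof}
We drop the index $i$ and write $v=(v^1,\ldots,v^m)$. Let $\FF$ be the algebraic closure of $k(x,y)$ in $\MM$. By (c), $\MM\otimes_\FF\MM$ is an integral domain. Consider the ring homomorphism
$$
\iota:\MM[X]\to\MM\otimes_\FF\MM,\qquad X_s\mapsto v^s\otimes1,\qquad \varphi\mapsto1\otimes\varphi\quad(\varphi\in\MM).
$$
It vanishes on $\ago$, and its composite with the multiplication map is $Q\mapsto Q(v)$. So it suffices to prove that $\iota(\ell)\ne0$.

Assume that $\iota(\ell)=\sum v^s\otimes\Theta_s=0$. Then $v$ lies in the $\MM$-span $\mathcal R_\MM$ of
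$$
\mathcal R=\{L\in\FF^m:\ L\Theta=0\}.
$$
Both spaces are stable under $L\mapsto\partial_xL+L\mathbf A$ and $L\mapsto\partial_yL+L\mathbf B$. Therefore $\mathcal R_\MM V^{-1}$ is stable under $\partial_x$ and $\partial_y$, and its basis in reduced echelon form is constant. Thus $\mathcal R_\MM$ has a basis of horizontal rows. They are holomorphic and linearly independent at every point.

Choose columns in which this basis has a minor of maximal size that does not vanish at $(\xi,\xi)$. Let $\mathbf L$ be the matrix of the unique basis of $\mathcal R_\MM$ that reduces to the identity in these columns. It is holomorphic at $(\xi,\xi)$. It can also be computed from a basis of $\mathcal R$, so its entries lie in $\FF$.

We have $v=v^*\mathbf L$, where $v^*$ consists of the entries of $v$ in the chosen columns. Put $L(z)=v^*(\xi,\xi)\,\mathbf L(z,z)$. Then $L(\xi)=\lambda$ and $L(z)\Theta(z,z)=0$. The entries of $v^*(\xi,\xi)$ are algebraic numbers. Each entry of $\mathbf L$ satisfies a polynomial equation over $k[x,y]$ that is not divisible by $x-y$, so the entries of $L(z)$ are algebraic over $\Qbar(z)$. Hence $\lambda$ lifts, which is a contradiction.
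\end{proof}

\subsection{Choice of a set of points and of a degree}\label{ssec33}

By a \emph{form} we mean a homogeneous polynomial in $X$. For $I\subset\{1,\ldots,J\}$, let $\ago_I$ be the ideal generated by the forms over $k(x,y)$ that vanish at $v_i$ for all $i\in I$. Let $H_I(n)$ be the dimension of the part of degree $n$ of $k(x,y)[X]/\ago_I$.

\begin{lem}\label{lem3}
There exist a non-empty set $I$ and an integer $N$, with $D\le N\le N_0$, such that:

$(i)$ every form $P\notin\ago_I$ over $k(x,y)$ of degree at most $N_0$ satisfies $P(v_i)\ne0$ for more than $J_0$ indices $i\in I$;

$(ii)$ $H_I(n)\ge H_I(N)/2$ for $N-D\le n\le N$.
\end{lem}

\begin{proof}
Start with $I=\{1,\ldots,J\}$. If a form $P$ violates $(i)$, remove from $I$ the indices with $P(v_i)\ne0$. This removes at most $J_0$ indices. It also decreases $\sum_{n\le N_0}H_I(n)$, which is at most $(N_0+1)^m$ initially. Since \eqref{eq:goal} is false, the process stops at a non-empty set $I$ that satisfies $(i)$.

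Multiplication by a rational linear form that vanishes at no $\lambda_i$ is injective modulo $\ago_I$. Hence $H_I$ is non-decreasing. Suppose that $H_I(jD)>2H_I((j-1)D)$ for all $1\le j\le N_0/D$. As $H_I(0)=1$, we get $H_I(N_0)>D^{2m}\ge(N_0+1)^m$, which is impossible. This gives $(ii)$.
\end{proof}

We fix $I$ and $N$, and write $\ago=\ago_I$ and $H=H_I$. For each $n$, let $\mathcal B_n$ be a set of $H(n)$ monomials that is a basis of the forms of degree $n$ modulo $\ago$.

\subsection{The auxiliary form}\label{ssec34}

We introduce a parameter $U$ that tends to infinity, \emph{all previous data being fixed}. The symbols $O$ and $o$ refer to this limit and may depend on all these data. This is why the heights of the $\lambda_i$ play no role. We put
$$
L_1=\Big\lfloor\frac{\eps U}{\eta}\Big\rfloor,\qquad T_1=\Big\lfloor\frac{\eps U}{N_0}\Big\rfloor,\qquad L_2=T_2=\Big\lfloor\frac{\eps U}{\log U}\Big\rfloor .
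$$

\begin{lem}\label{lem4}
For every large $U$, there is a form $P\notin\ago$ of degree at most $N$ with the following properties. Its coefficients are polynomials in $\Z[x,y]$ of degree $<L_1$ in $x$ and $<L_2$ in $y$, whose own coefficients are at most $e^{\eps U}$ in absolute value. For every $i\in I$,
\begin{equation}\label{eq:small}
P(v_i)=O(e^{-U})\quad\text{for }|x-\xi_i|\le r,\ |y-\xi_i|\le r .
\end{equation}
\end{lem}

\begin{proof}
Consider
$$
\Phi=P_0+P_1\ell+\cdots+P_D\ell^D,
$$
where $P_j$ is a combination of the monomials of $\mathcal B_{N-j}$, with coefficients in $\Z[x,y]$ of degrees $<L_1$ and $<L_2$. By Lemma \ref{lem3}$(ii)$, there are at least $\frac12DH(N)L_1L_2$ unknown integers.

There is a non-zero $b_0\in k[x,y]$, independent of $U$, such that
$$
b_0\Phi\equiv\sum_{\beta\in\mathcal B_N}\Phi_\beta\,\beta\pmod{\ago\MM[X]},
$$
where each $\Phi_\beta$ is a linear combination of the coefficients of the $P_j$, with multipliers that are fixed polynomials in $x$, $y$ and $\Theta$. In particular $\Phi_\beta$ is holomorphic for $|x-z_0|<20r$ and $y\in\CC\setminus S$.

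\smallskip
\emph{Step 1: growth.} Let $\mathcal X_R$ be the set of $y$ such that $|y|\le R$ and $\operatorname{dist}(y,S)\ge1/R$. By Gronwall's lemma there is $\rho\ge1$, depending only on $B$ and $q$, such that $\|F\|\le\exp(R^\rho)$ on $\mathcal X_R$ for large $R$. We take $R=U^{1/(2\rho)}$. Suppose that the unknown integers are bounded by $e^{\eps U}$. By \eqref{eq:disc}, and since $c_4$ is large,
\begin{equation}\label{eq:growth}
|\Phi_\beta|\le\exp\big(\eps U+c_3\eta L_1+L_2\log R+o(U)\big)\le e^U
\end{equation}
for $|x-z_0|\le9r$ and $y\in\mathcal X_R$. Write
$$
\Phi_\beta=\sum_{j\ge0}\varphi_{\beta,j}(y)\Big(\frac{x-z_0}{9r}\Big)^j,\qquad \varphi_{\beta,j}(y)=\sum_{l\ge0}\varphi_{\beta,j,l}\,(y-z_0)^l .
$$
Cauchy's inequality gives $|\varphi_{\beta,j}|\le e^U$ on $\mathcal X_R$.

\smallskip
\emph{Step 2: the box principle.} Let $\sigma$ be the cardinality of $S$ and put
$$
c_6=8\rho(\sigma+1),\qquad\Sigma_1=\lceil2U\rceil,\qquad\Sigma=\Big\lceil\frac{8\rho U}{\log U}\Big\rceil,\qquad\Sigma_2=(\sigma+1)\Sigma .
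$$
The $H(N)\Sigma_1\Sigma_2$ numbers $\varphi_{\beta,j,l}$ with $j<\Sigma_1$ and $l<\Sigma_2$ are linear in the unknowns. They are bounded by $e^Ur^{-l}\le e^{2U}$. The disc of radius $e^{2U}$ is covered by $e^{(2c_6+5)U}$ sets of diameter at most $e^{-c_6U}$. Moreover
\begin{equation}\label{eq:box}
\tfrac12\,\eps DL_1L_2>(2c_6+5)\Sigma_1\Sigma_2
\end{equation}
if $c_5$ is large. Indeed, the two sides are asymptotic to $D\eps^3U^2/(2\eta\log U)$ and $2c_6(2c_6+5)U^2/\log U$. By the box principle we can choose the unknowns, not all zero and bounded by $e^{\eps U}$, in such a way that
\begin{equation}\label{eq:coef}
|\varphi_{\beta,j,l}|\le e^{-c_6U}\qquad(\beta\in\mathcal B_N,\ j<\Sigma_1,\ l<\Sigma_2).
\end{equation}

\smallskip
\emph{Step 3: Schwarz's lemma.} Fix $\beta$ and $j<\Sigma_1$. Let $p(y)$ be the Taylor polynomial of $\varphi_{\beta,j}$ at $z_0$ of degree $<\Sigma_2$. By \eqref{eq:coef}, we have on $\mathcal X_R$
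$$
|p|\le\Sigma_2\,e^{-c_6U}(2R)^{\Sigma_2}\le e^{-c_6U/2+o(U)}\le e^{-2U}.
$$
Put $\chi(y)=(y-z_0)^{\sigma+1}\prod_{s\in S}(y-s)^{-1}$. The function $(\varphi_{\beta,j}-p)\chi^{-\Sigma}$ is holomorphic on $\mathcal X_R$. We have $1/\chi=O(1/R)$ on the boundary of $\mathcal X_R$, and $\chi=O(1)$ on $\Delta$. Since $\Sigma\log R\ge4U$, the maximum principle gives
$$
|\varphi_{\beta,j}-p|\le e^{U-4U+o(U)}\quad\text{on }\Delta .
$$
Hence $|\varphi_{\beta,j}|\le2e^{-2U}$ on $\Delta$. It follows that, on $\Delta^2$,
\begin{equation}\label{eq:phismall}
|\Phi_\beta|\le2\Sigma_1e^{-2U}+e^U\sum_{j\ge\Sigma_1}3^{-j}\le e^{-U}.
\end{equation}

\smallskip
\emph{Step 4: division by $\ell$.} Let $j$ be the least index such that $P_j\ne0$, and put $P=P_j$. Then $P\notin\ago$, because $P$ is supported on $\mathcal B_{N-j}$.

Fix $i\in I$. On the forms of degree $N-j$ over $\MM$, Lemma \ref{lem2} shows that the linear map $Q\mapsto Q(v_i)$ factors through $Q\mapsto\ell^jQ\bmod\ago\MM[X]$. We apply this to $Q=\Phi/\ell^j$, whose value at $v_i$ is $P(v_i)$ because $\ell(v_i)=0$. After clearing denominators we get
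$$
b\,P(v_i)=\sum_{\beta\in\mathcal B_N}b_\beta\Phi_\beta .
$$
Here $b\ne0$ and the $b_\beta$ are holomorphic on $\Delta^2$. They depend on $i$ and $j$, but not otherwise on $U$. By \eqref{eq:phismall}, $b\,P(v_i)=O(e^{-U})$ on compact subsets of $\Delta^2$.

Every point of $\Delta^2$ is the centre of a small disc, contained in a complex line, on whose boundary $b$ does not vanish. The same is true of nearby parallel discs. By the maximum principle on these discs, $P(v_i)=O(e^{-U})$ on compact subsets of $\Delta^2$. This proves \eqref{eq:small}.
\end{proof}

\subsection{Vanishing at the bad points}\label{ssec35}

\begin{lem}\label{lem5}
For large $U$ and every $i\in I$, the derivatives $\partial_x^j\partial_y^l\big(P(v_i)\big)$ with $j<T_1$ and $l<T_2$ vanish at $(\xi_i,\xi_i)$.
\end{lem}

\begin{proof}
We drop the index $i$. We have $v=\lambda\,(V_1(x)\otimes V_2(y))$, where $V_1'=-V_1A$, $V_2'=-V_2B$, and both matrices are the identity at $\xi$.

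Let $e_0$ bound the degrees of $q$, $qA$ and $qB$. We have $V_1^{(n)}=q^{-n}V_1M_n$, where $M_0$ is the identity and
$$
M_{n+1}=qM_n'-nq'M_n-qAM_n .
$$
Thus $M_n$ has entries in $\mathcal O_k[x]$ of degree at most $e_0n$, and the conjugates of their coefficients are bounded by $c^nn!$. The same holds for the matrices $\widetilde M_n$ attached to $V_2$. Since the dual of $Y'=AY$ is a $G$-system, there is a positive integer $Q_0\le c^{T_1}$ such that $Q_0M_n/n!$ has entries in $\mathcal O_k[x]$ for all $n\le T_1$.

Let $a\le e^\eta$ be a denominator of $\xi$ and put $\omega=a^{e_0}q(\xi)$. This is a non-zero algebraic integer whose conjugates are bounded by $e^{c\eta}$. With $x=\xi+\omega x'$ and $y=\xi+\omega y'$ we get
$$
V_1=\sum_{n\ge0}\frac{a^{e_0n}M_n(\xi)}{n!}\,x'^n,\qquad V_2=\sum_{n\ge0}\frac{a^{e_0n}\widetilde M_n(\xi)}{n!}\,y'^n .
$$
In both series, the conjugates of the $n$-th coefficient are bounded by $e^{c\eta n}$.

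Let $\alpha\in K$ be the coefficient of $x'^jy'^l$ in $P(v)$, where $j<T_1$ and $l<T_2$. It is a sum of $U^{O(1)}$ products, so its conjugates are bounded by
$$
\exp\big(\eps U+c\eta(L_1+L_2+T_1+T_2)+o(U)\big)\le e^{c\eps U}.
$$
The series $\sum u_ny'^n/n!$ with algebraic integers $u_n$ form a ring. Hence, if $a_0$ is a denominator of $\lambda$, the integer
$$
a_1=a_0^N\,a^{L_1+L_2}\,Q_0^N\,l!
$$
is a denominator of $\alpha$. We have $a_1\le e^{c\eps U}$, because $\eta L_1$, $NT_1$ and $T_2\log T_2$ are at most $\eps U$. Finally, \eqref{eq:small}, \eqref{eq:disc} and Cauchy's inequality give
$$
|\alpha|\le O(e^{-U})\,(|\omega|/r)^{j+l}\le e^{-U+c\eps U}.
$$
The norm of the algebraic integer $a_1\alpha$ is therefore at most $\exp(-U+c_7d\eps U)$ in absolute value, where $c_7$ does not depend on $c_4$ or $c_5$. We choose $c_4>c_7$, and then $\alpha=0$.
\end{proof}

\subsection{The zero estimate}\label{ssec36}

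We need the following simple form of Dyson's lemma.

\begin{lem}\label{lem6}
Let $\Pi\in\CC[x,y]$ be non-zero, of degree at most $a$ in $x$ and at most $b$ in $y$. Let $t_1>b$ and $t_2\ge1$ be integers. If the derivatives $\partial_x^j\partial_y^l\Pi$ with $j<t_1$ and $l<t_2$ vanish at $J'$ distinct points $(\xi_i,\xi_i)$, then
$$
J'\le\frac b{t_2}+\frac{b+1+t_2}{t_2}\cdot\frac a{t_1-b}.
$$
\end{lem}

\begin{proof}
Write $\Pi=\sum_{s=1}^np_s(x)q_s(y)$ with $n$ minimal. Both families are linearly independent, and $n\le b+1$. Let $n_i$ be the rank of the matrix $(q_s^{(l)}(\xi_i))_{s\le n,\,l<t_2}$.

The polynomials $\partial_y^l\Pi(x,\xi_i)$, $l<t_2$, span a subspace of dimension $n_i$ in the span of the $p_s$. They vanish at $\xi_i$ to order at least $t_1$. So the Wronskian of the $p_s$ vanishes there to order at least $n_i(t_1-b)$. Its degree is at most $na$, whence
$$
\sum_i n_i\le\frac{na}{t_1-b}.
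$$
Let $o_1<\cdots<o_n$ be the orders at $\xi_i$ of the non-zero elements of the span of the $q_s$. Exactly $n_i$ of them are smaller than $t_2$. The order at $\xi_i$ of the Wronskian of the $q_s$ is thus
$$
\sum_s(o_s-s+1)\ge(n-n_i)(t_2-n_i)\ge nt_2-n_i(n+t_2).
$$
Its degree is at most $nb$. Hence $J'nt_2\le nb+(n+t_2)\sum_in_i$, and the lemma follows.
\end{proof}

We now prove \eqref{eq:goal}. Consider the derivations
$$
\nabla_x=\partial_x-\sum_s(X\mathbf A)_s\frac{\partial}{\partial X_s},\qquad \nabla_y=\partial_y-\sum_s(X\mathbf B)_s\frac{\partial}{\partial X_s}.
$$
They annihilate the entries of $XV^{-1}$. Let $\psi_1,\ldots,\psi_u$ be a basis of the $\CC$-span $\mathcal V$ of the coefficients of the form $P(XV)$. Then $u\le(N_0+1)^{m-1}$ and
$$
P(X)=\sum_{s=1}^u\psi_s\,Q_s(XV^{-1}),
$$
where the $Q_s$ are linearly independent forms with constant coefficients. In particular $P(v_i)\in\mathcal V$ for every $i$.

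By the theorem on generalized Wronskians \cite{BD}, there are multi-indices $\tau_1,\ldots,\tau_u$ of length $<u$ such that $W=\det(\partial^{\tau_j}\psi_s)$ is not zero. We have
$$
\nabla^{\tau_j}P=\sum_{s=1}^u(\partial^{\tau_j}\psi_s)\,Q_s(XV^{-1}).
$$
Consequently some $u\times u$ minor of the matrix of coefficients of the forms $\nabla^{\tau_j}P$ is the product of $W$ by a non-zero holomorphic function on $\Delta^2$. This minor is a rational function. Multiplying it by $(q(x)q(y))^{u^2}$, we obtain a non-zero polynomial $\Pi$ with
$$
\deg_x\Pi\le uL_1+O(1),\qquad\deg_y\Pi\le uL_2+O(1).
$$

Let $i\in I$ be such that $P(v_i)\ne0$. By Lemma \ref{lem3}$(i)$ there are more than $J_0$ such indices. Give the monomial $(x-\xi_i)^j(y-\xi_i)^l$ the weight $j/T_1+l/T_2$. By Lemma \ref{lem5}, every monomial in the Taylor series of $P(v_i)$ has weight at least $1$.

A change of basis of $\mathcal V$ multiplies $W$ by a constant, and we may take $P(v_i)$ as the first basis vector. So every monomial in $W$, and hence in $\Pi$, has weight at least $1-u/T_1-u/T_2$. This exceeds $2/3$ for large $U$.

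We apply Lemma \ref{lem6} with $t_1=\lfloor T_1/3\rfloor$ and $t_2=\lfloor T_2/3\rfloor$, which is allowed because $L_2=o(T_1)$. Since $L_1/T_1\to N_0/\eta\le N_0$, letting $U\to\infty$ gives
$$
J_0\le 15\,(N_0+1)^{2m-2}N_0,
$$
where we used $3u+3u(3u+1)N_0\le15u^2N_0$. This contradicts \eqref{eq:param}. Hence \eqref{eq:goal} holds, and Theorem \ref{th4}$(i)$ is proved.

\subsection{The single-valued case}\label{ssec37}

Assume that $g=1$, and let $\xi_1,\ldots,\xi_J$ be any distinct $d$-bad points. We omit the covering of \S\ref{ssec31}. Instead we take for $\Delta$ a simply connected domain, relatively compact in $\CC\setminus S$, that contains all these points. We choose $z_0\in\Delta$, and $r>0$ so small that the closed discs of radius $r$ around $z_0$ and the $\xi_i$ lie in $\Delta$.

We repeat the proof with the variable $x$ deleted, and with
$$
D=\lceil c_5\eps^{-2}\rceil,\qquad J_0=(N_0+1)^{m-1}.
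$$
Lemmas \ref{lem2} and \ref{lem3} are unchanged. In Lemma \ref{lem4}, condition \eqref{eq:box} becomes $\frac12\eps DL_2>(2c_6+5)\Sigma_2$, which holds for large $c_5$. In Lemma \ref{lem5}, every factor that depends on $\xi_i$ or $r$ is now $e^{O(L_2+T_2)}=e^{o(U)}$. So no bound on the heights is needed.

In \S\ref{ssec36} we obtain a non-zero polynomial $\Pi(y)$ of degree at most $uL_2+O(1)$. It vanishes to order at least $T_2-u$ at more than $J_0\ge u$ points. This is impossible for large $U$, since $L_2=T_2$.

Therefore $J\le(N_0+1)^{2m-1}$. As $N_0\le c\,d^2\log(2d)$, this proves Theorem \ref{th4}$(ii)$.

\section{Applications to \antie-functions}\label{sec4}

\subsection{Proof of Theorem \ref{th2}}

Let $\mathcal K$ be the field generated over $\Qbar(z)$ by the functions $\fgo_{i,\theta}(1/z)$. Its elements have asymptotic expansions in $\Qbar((1/z))$. By (b), they are meromorphic on the Riemann surface of the logarithm.

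An element of $\mathcal K$ that is algebraic over $\Qbar(z)$ is therefore a rational function of some root of $z$. Its expansion at infinity shows that it belongs to $\Qbar(z)$. By (c), elements of $\mathcal K$ that are linearly independent over $\Qbar(z)$ are independent.

Write $\fgo=(\fgo_1,\ldots,\fgo_n)$ and $X=(X_1,\ldots,X_n)$. Among the monomials of degree at most $t$, choose $M_1,\ldots,M_s$ such that the series $M_j(\fgo(z))$ form a basis of the $\Qbar(z)$-span of all the $M(\fgo(z))$. For each monomial $M$ of degree at most $t$, write
$$
b(z)M(\fgo(z))=\sum_{j=1}^sb_{M,j}(z)M_j(\fgo(z)),
$$
where $b\ne0$ and the $b_{M,j}$ are polynomials over a number field $k$.

The sums of the series $M_j(\fgo(1/z))$ are independent, so Theorem \ref{th1} applies to them in the half-plane $|\arg z-\theta|<\pi/2$. We discard the points that are $d[k:\Q]$-exceptional for these functions, and those where $b(1/\xi)=0$.

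At any other point, let $P=\sum_Mp_MM$ be as in the statement. Linear independence of the values over $Kk$ gives $\sum_Mp_Mb_{M,j}(1/\xi)=0$ for every $j$. Hence the polynomial
$$
Q(Z,X)=\frac1{b(1/\xi)}\sum_Mp_M\Big(b(Z)M(X)-\sum_{j=1}^sb_{M,j}(Z)M_j(X)\Big)
$$
has the required properties.

\subsection{Proof of Corollary \ref{cor1}}

Put $\operatorname{Ein}(z)=\int_0^z(1-e^{-t})\,dt/t$. For $\operatorname{Re}z>0$ we have the classical formula
\begin{equation}\label{eq:delta}
\delta(z)=e^z\int_z^\infty\frac{e^{-t}}t\,dt=e^z\operatorname{Ein}(z)-e^z(\gamma+\log z).
\end{equation}
Thus $1$, $e^z$ and $\delta(z)$ are integral linear combinations of the components of $g\otimes F$, where
$$
g={}^t(1,\gamma+\log z),\qquad F={}^t(1,e^z,e^z\operatorname{Ein}(z)).
$$
These vectors are as in \S\ref{ssec22}, with $m=6$. Both $\delta(z)$ and $e^{-z}\delta(z)$ have infinitely many branches, so the pairs $(1,\delta)$ and $(e^z,\delta)$ are independent. The bound of \S\ref{ssec23}, with $d=1$ and $h=\log X$, gives the corollary.

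\subsection{Proof of Corollary \ref{cor2}}

By Theorem \ref{th1}, it is enough to show that the four functions are independent. Consider a relation
$$
a_0+a_1F+a_2G+a_3\,\fgo_\theta(1/z)=0
$$
with algebraic functions $a_j$. Continue it to the part near infinity of a closed sector of opening slightly larger than $\pi$, bisected by $\theta$. There $\fgo_\theta(1/z)$ is bounded. Algebraic functions and the branches of $G$ have at most polynomial growth there, since $G$-systems have regular singularities \cite[\S3]{andre}.

If $a_1\ne0$, then $F$ has polynomial growth in this sector. It has exponential type, and the complementary sector has opening $<\pi$. By the Phragm\'en--Lindel\"of principle $F$ is a polynomial, which is excluded. So $a_1=0$.

If $a_3\ne0$, then $\fgo_\theta(1/z)$ satisfies a differential equation with a regular singularity at infinity. Its asymptotic expansion satisfies the same equation, and therefore converges. Then $\fgo$ is a polynomial, which is excluded. So $a_3=0$.

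Finally $a_2=a_0=0$, because $G$ is transcendental.

\noindent Keywords: $E$-functions, \antie-functions, $G$-functions, Gompertz's constant, Siegel--Shidlovskii theorem, Schneider--Lang theorem.

\medskip

\noindent MSC 2020: 11J91 (Primary), 11J72, 34M30 (Secondary).

\end{document}
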